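\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\aI}{\alpha_{\mathrm{I}}}
\newcommand{\aII}{\alpha_{\mathrm{II}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Complex shooting with degree theory: Self-similar pinch-off by surface diffusion and rupture of thin films}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the surface diffusion flow in $\R^3$ has infinitely many smooth, complete, embedded self-similar solutions which pinch off to a double cone in finite time. Such solutions were found numerically in 1998. The same theorem gives infinitely many self-similar solutions for the line rupture of a thin film under van der Waals forces. The proof is a shooting argument in which the initial datum, the scale of the profile and the path of integration are all complex. A target map of degree one selects the initial datum as a holomorphic function of the scale. An integrated form of the argument principle then forces this function to be real at infinitely many real scales, and each of them yields a profile. No computer assistance is used.
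\end{abstract}

{\small \noindent{\bf Keywords:}\, Degree theory; Pinch-off; Self-similar solutions; Shooting; Surface diffusion; Thin-film equation.\\
\noindent{\bf Mathematics Subject Classification:}\, 34B40; 34M60; 35C06; 47H11; 53E40; 76A20.}

\section{Introduction}
In this paper we construct backward self-similar singularities for two fourth-order parabolic equations. Both constructions follow from one existence theorem for a class of ordinary differential equations on the line. Our starting point is the combination of shooting and degree theory developed by Villavert \cite{V}, following Li \cite{Li}, for poly-harmonic systems. In that method a shot is stopped when it reaches a wall, and its stopping point defines a {\bf target map}. This map is the identity on the wall, so it has a zero, and the zero is a shot which survives. We carry this out along paths in the complex plane and then show how to return to real solutions.

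The main example is the surface diffusion flow of Mullins \cite{Mu}, in which the normal velocity of a surface is the surface Laplacian of its mean curvature. For a surface of revolution with radius $h(z,t)$ it reads
\begin{equation}\label{SD}
h_t=\frac1h\Big(\frac{h\,H_z}{\sqrt{1+h_z^2}}\Big)_z,\qquad
H=\frac1{h\sqrt{1+h_z^2}}-\frac{h_{zz}}{(1+h_z^2)^{3/2}}.
\end{equation}
The second example is the equation for the thickness of a viscous film driven by surface tension and van der Waals attraction,
\begin{equation}\label{TF}
h_t+\big(h^3h_{zzz}+h^{-1}h_z\big)_z=0.
\end{equation}
In both cases one wants to know how $h$ can reach zero in finite time.

Let us recall the earlier work. Well-posedness of the surface diffusion flow, and its behaviour near spheres and cylinders, are treated in \cite{EMS,LS}. Singularities are known for immersed plane curves, and the lemniscate shrinks self-similarly \cite{EGMWW}. For embedded surfaces, computations show that a perturbed cylinder can pinch off \cite{CFM}. Wong, Miksis, Voorhees and Davis \cite{WMVD} and Bernoff, Bertozzi and Witelski \cite{BBW} found numerically that the pinch-off is self-similar and conical, and \cite{BBW} reports a countable family of profiles with decreasing cone angles. For \eqref{TF}, criteria for finite-time rupture are studied in \cite{CK}, and a countable family of self-similar profiles was computed by Zhang and Lister \cite{ZL}; see also \cite{WB}. These families have become standard examples of self-similar singularities \cite{EF}. To our knowledge, however, no member of either family has been proved to exist.

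The closest analysis is that of Chapman, Trinh and Witelski \cite{CTW}. They wrote the profile equation for \eqref{TF} as a singular perturbation of a second-order equation, and showed by formal exponential asymptotics that the profiles are selected by terms lying beyond all orders. We take from them the idea of studying this singular limit. Rigorous selection results of this kind, such as \cite{XT} for viscous fingers, normally require a detailed study of the complex singularities of the limiting solution. For the similar two-parameter shooting problem attached to the nonlinear Schr\"odinger equation, individual profiles have been obtained with computer assistance \cite{DF,DS}.

Our proof does not locate any complex singularity. It uses only that the limiting solution has none on the real and imaginary axes. Let $\omega$ be the large parameter of the problem. Shooting in a nearly real direction selects an initial datum $\aI(\omega)$, and shooting in a nearly imaginary direction selects a second one, $\aII(\omega)$. Both are holomorphic in a quadrant. They are exponentially close for imaginary $\omega$, and $\aII$ is real for real $\omega$. Since holomorphic maps have non-negative degree, $\aI-\aII$ cannot stay in an open half-plane as $\omega\to+\infty$. Hence $\aI(\omega)$ is real for arbitrarily large real $\omega$, and we show that every such value gives a profile. Besides the target map of \cite{V}, the classical ingredients are Wa\.zewski's exit principle \cite{Wa}, the progressive paths of WKB theory \cite{Ol}, the cone estimate of invariant manifold theory, and Carleman's formula \cite{Ti}.

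Section \ref{sec2} states the results. Section \ref{sec3} defines the target map and proves the general theorem, postponing the estimates on individual shots. Section \ref{sec4} proves those estimates and the two corollaries.

\section{Preliminaries and Main Results}\label{sec2}
Fix a real number $N>2$. For a positive function $r=r(x)$ we write
\begin{equation}\label{vars}
D=r\frac{d}{dx},\quad p=r_x,\quad y=Dp,\quad M=xr^{N-1},\quad P=r^{N-1}(r-xr_x).
\end{equation}
We look for even solutions, with $r(0)=1$, of the fourth-order equation
\begin{equation}\label{ODE}
\ep^2D^2y+y=P+p^2+\ep^2(E_0+E_1\,Dy).
\end{equation}
The functions $E_0$ and $E_1$ are subject to the following conditions:
\begin{enumerate}[(a)]
\item they are real polynomials in $p$, $y$, $P$, $\ep^2$ and $(1+\ep^2p^2)^{-1}$;
\item $E_0$ is even in $p$ and $E_1$ is odd in $p$;
\item $E_0=0$ when $p=y=P=0$.
\end{enumerate}
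In particular $E_0=O(|p|^2+|y|+|P|)$ on bounded complex sets when $|\ep|$ is small. For $\ep=0$ the problem reduces to
\begin{equation}\label{limit}
(r_x/r)_x=r^{N-3}(r-xr_x),\qquad r(0)=1,\quad r_x(0)=0.
\end{equation}

\begin{lemma}\label{Llimit}
The solution $r_0$ of \eqref{limit} exists on $\R$, and $r_0(x)/x$ has a limit $c_*\in(0,\infty)$ as $x\to\infty$. Regard the associated quantities $M_0,p_0,y_0$ as functions of $\zeta=\int_0^x dx/r_0$. Then, for some $B>0$,
\[
M_0\sim Be^{Nc_*\zeta},\qquad |y_0|+|p_0-c_*|=O(1/M_0)\qquad\text{as }\zeta\to\infty.
\]
\end{lemma}

This is proved in Section \ref{sec4}. Our general result is the following.

\begin{theorem}\label{T1}
Let $N>2$ and assume (a)--(c). There is a sequence $\ep_n\downarrow0$ such that \eqref{ODE} with $\ep=\ep_n$ has a positive, even, real-analytic solution $r_n$ on $\R$ with $r_n(0)=1$ and
\begin{equation}\label{asym}
r_n=c_nx+O(x^{1-N}),\qquad r_n'=c_n+O(x^{-N}),\qquad r_nr_n''\to0\qquad\text{as }x\to\infty.
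\end{equation}
Here $c_n>0$, $c_n\to c_*$, and $r_n\to r_0$ in $C^2_{\mathrm{loc}}(\R)$.
\end{theorem}

The choices $N=4$ and $N=5/2$ give the two applications.

\begin{corollary}\label{C1}
There are infinitely many positive, even, real-analytic functions $U_n$ on $\R$ such that
\[
h(z,t)=(-t)^{1/4}U_n\big(z/(-t)^{1/4}\big),\qquad t<0,
\]
solves \eqref{SD}, and $U_n(\xi)=a_n|\xi|+O(|\xi|^{-3})$ as $|\xi|\to\infty$. The slopes satisfy $a_n>0$, $a_n\to0$ and $a_n/U_n(0)^2\to c_*/2$, where $c_*$ corresponds to $N=4$. For each $t<0$ the surface is smooth, complete, embedded and of bounded curvature. As $t\uparrow0$ it converges uniformly to the double cone $h=a_n|z|$.
\end{corollary}

\begin{corollary}\label{C2}
There are infinitely many positive, even, real-analytic functions $V_n$ on $\R$ such that
\[
h(z,t)=(-t)^{1/5}V_n\big(z/(-t)^{2/5}\big),\qquad t<0,
\]
solves \eqref{TF}, and $V_n(\xi)=b_n|\xi|^{1/2}+O(|\xi|^{-2})$ as $|\xi|\to\infty$, with $b_n>0$ and $b_n\to0$. As $t\uparrow0$, $h$ converges uniformly to $b_n|z|^{1/2}$.
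\end{corollary}

\begin{remark}
These are existence results, and the profiles are obtained in the regime of small slopes. We do not identify the first profile of either numerical family, and we make no claim about stability or about closed surfaces.
\end{remark}

\section{Proof of Theorem \ref{T1}}\label{sec3}
From now on $\ep$ is complex, $\omega=1/\ep$, and $\delta=|\ep|$ is small. The positive constants $C,c$ do not depend on $\omega$, on the path or on the shooting parameter. The symbol $o(1)$ refers to $\delta\to0$ and has the same uniformity.

Put $Y=P+p^2$ and $w=\ep Dy$, and read $D$ as $d/d\zeta$. Then \eqref{ODE} becomes the autonomous system
\begin{equation}\label{sys}
\begin{gathered}
DM=NpM+P,\qquad Dp=y,\qquad DY=(N-1)pP+(2p-M)y,\\
Dy=\omega w,\qquad Dw=\omega(Y-y)+\ep E_0+E_1w,
\end{gathered}
\end{equation}
where $P=Y-p^2$. Note that $DP=(N-1)pP-My$. We shoot from
\begin{equation}\label{data}
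(M,p,Y,y,w)=(0,0,1,1-\alpha,0),\qquad \alpha\in\C.
\end{equation}
If $\omega$ and $\alpha$ are real, a solution of \eqref{sys}--\eqref{data} gives a positive solution of \eqref{ODE} through
\begin{equation}\label{recover}
r=\exp\int_0^\zeta p,\qquad x=\int_0^\zeta r.
\end{equation}
Indeed, $xr^{N-1}$ and $r^{N-1}(r-xp)$ solve the same linear initial value problem as $M$ and $P$. This solution is even because, by (b), the system is unchanged when $\zeta,M,p,w$ all change sign.

The principal part of the equations for $(Y,y,w)$ has eigenvalues $\omega K$, where
\[
K^3+K+\mu=0,\qquad \mu=\ep M.
\]
We parametrize the roots by a variable $\sigma$, setting $\sigma_j=e^{2\pi ij/3}\sigma$ and
\[
\mu=\frac{\sigma^{-3}-\sigma^3}{3\sqrt3},\qquad K_j=\frac{\sigma_j-\sigma_j^{-1}}{\sqrt3},\qquad j=0,1,2.
\]
At $\sigma=1$ we have $\mu=0$ and $(K_0,K_1,K_2)=(0,i,-i)$, while $\sigma=0$ corresponds to $M=\infty$. Let
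\[
v=-iK_1,\qquad \nu_j=K_j/K_1,\qquad \nu=\nu_0,
\]
so that $\nu_1=1$ and $\nu_2=-1-\nu$. Let $\mathcal B$ be the finite subset of the unit circle on which $\sigma^6=-1$ or $K_1=0$. Off $\mathcal B$ the roots are distinct. We introduce $Z_j=Y+K_j^2y+K_jw$, with inverse
\begin{equation}\label{inverse}
(Y,y,w)=\sum_{j=0}^2\frac{Z_j}{1+3K_j^2}\,(1+K_j^2,\,1,\,K_j).
\end{equation}
Finally we change time by $d\psi=v\,d\zeta$. The unknown $X=(\sigma,p,Z_0,Z_1,Z_2)$ then solves
\begin{equation}\label{NF}
\frac{d\sigma}{d\psi}=\frac{Np\mu+\ep P}{v\,\mu_\sigma},\qquad
\frac{dp}{d\psi}=\frac yv,\qquad
\frac{dZ_j}{d\psi}=i\omega\nu_jZ_j+F_j,
\end{equation}
with $X(0)=(1,0,1,\alpha,\alpha)$, where
\begin{equation}\label{Fj}
vF_j=(N-1)pP+2py+K_j(\ep E_0+E_1w)-\frac{(2K_jy+w)(Np\mu+\ep P)}{1+3K_j^2}.
\end{equation}
At $\sigma=0$ the functions $K_j$ and $v$ have simple poles, and \eqref{inverse} gives $Y=O(1)$, $y=O(\sigma^2)$, $w=O(\sigma)$. So the singularity of \eqref{NF} there is removable. Also $d\sigma/d\psi=O(\sigma^2)$, so $\sigma$ never reaches $0$. On each compact subset of $(\C\setminus\mathcal B)\times\C^4$, the functions $\nu_j$, $F_j$ and the first two right-hand sides in \eqref{NF} are therefore holomorphic, bounded and Lipschitz, uniformly for small $\ep$.

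A \emph{path} is a polygonal curve $\gamma(s)$ in the $\psi$-plane with $\gamma(0)=0$ and $\dot\gamma=e^{i\theta}$, where a dot means $d/ds$. The \emph{shot} with parameter $\alpha$ is the solution $X(s)$ of \eqref{NF} along $\gamma$. Its growth rates are
\[
\lambda_j=\Re(i\omega\dot\gamma\nu_j).
\]
Thus $\lambda_1=-|\omega|\sin(\arg\omega+\theta)$ and $\lambda_2=-\lambda_0-\lambda_1$.

Let $\mathcal Q$ be the closed first quadrant. We call three types of path \emph{admissible} for $\omega$. They involve small positive constants $\kappa,\eta,\eta_1,\eta_2,s_0$ and a real constant $\beta$, all fixed in Section \ref{sec4}.
\begin{enumerate}[(I)]
\item Take $\omega_*\in\mathcal Q$ with $|\omega-\omega_*|<1$, and put
\[
\varphi=\arg\omega_*,\qquad t_1=\frac{\kappa\log|\omega_*|}{Nc_*},\qquad t_2=\frac{\log|\omega_*|-\beta+\eta}{Nc_*}.
\]
The path is infinite and has three legs, with directions
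\begin{equation}\label{rule}
\theta=\begin{cases}
|\omega_*|^{-1/4}&\text{if }\Re\gamma<t_1,\\
\arctan\dfrac{\eta}{Nc_*(t_2-t_1)}&\text{if }t_1<\Re\gamma<t_2,\\
\eta_1-\varphi&\text{if }\Re\gamma>t_2.
\end{cases}
\end{equation}
\item The path is a ray $se^{i\theta}$ with $|\theta-\pi/2|\le\eta_2$ and $\sin(\arg\omega+\theta)>\frac12\sin\eta_2$.
\item The path is a segment $se^{i\theta}$, $0\le s\le s_0$, with $\sin(\arg\omega+\theta)>\frac12\sin\eta_2$.
\end{enumerate}
A given path is admissible for an open set of $\omega$. Along it $\lambda_1\le-\Lambda$, where
\[
\Lambda=\delta^{-2/3}\ \text{ for type I},\qquad \Lambda=\tfrac12\delta^{-1}\sin\eta_2\ \text{ for types II and III}.
\]
The \emph{wall} is the set $|Z_2|=W(s)$, where $W=\delta^{1/2}$ for types I and III, and $W=\delta^{1/2}(1+s)^{-2}$ for type II. The next lemma, proved in Section \ref{sec4}, says that a shot can be lost only through the wall.

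\begin{lemma}\label{Lconf}
There is a compact set $\mathcal K\subset(\C\setminus\mathcal B)\times\C^4$ with the following property for small $\delta$. If a shot along an admissible path satisfies $|Z_2|\le W$ on $[0,L]$, then on this interval
\begin{equation}\label{conf}
X\in\mathcal K,\qquad \lambda_0\le C,\qquad |F_1|+|F_2|\le C\delta^{-1/2}W.
\end{equation}
\end{lemma}

In particular $\lambda_0\le\Lambda/4$ and $\lambda_2\ge3\Lambda/4$ there. Fix a compact neighbourhood $\mathcal K'$ of $\mathcal K$ in $(\C\setminus\mathcal B)\times\C^4$. The vector field \eqref{NF} is $O(1/\delta)$ on $\mathcal K'$, so its holomorphic flow $\Phi$ satisfies
\begin{equation}\label{flow}
\Phi^u(\mathcal K)\subset\mathcal K'\qquad\text{for }u\in\C,\ |u|\le c\delta.
\end{equation}

\begin{lemma}\label{Lsep}
Let $X,\tilde X$ be shots along the same admissible path, with parameters $\alpha,\tilde\alpha$. Suppose that $|Z_2|\le W$ and $\tilde X\in\mathcal K'$ on $[0,L]$. Then
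\[
e^{\Lambda L/2}|\alpha-\tilde\alpha|\le|Z_2(L)-\tilde Z_2(L)|\le C.
\]
\end{lemma}

\begin{proof}
Put $d_1=|Z_2-\tilde Z_2|$ and
\[
d_2=|Z_0-\tilde Z_0|+|Z_1-\tilde Z_1|+|p-\tilde p|+\delta^{-1/2}|\sigma-\tilde\sigma|.
\]
Subtract the two systems, keeping $i\omega\nu_j(\sigma)(Z_j-\tilde Z_j)$ as the main terms. The other terms contribute at most $C\delta^{-1/2}(d_1+d_2)\le\frac18\Lambda(d_1+d_2)$. Hence, almost everywhere,
\[
\dot d_1\ge\tfrac58\Lambda d_1-\tfrac18\Lambda d_2,\qquad \dot d_2\le\tfrac18\Lambda d_1+\tfrac38\Lambda d_2.
\]
Thus $\dot d_1-\dot d_2\ge\frac12\Lambda(d_1-d_2)$. Since $d_1(0)=d_2(0)=|\alpha-\tilde\alpha|$, we get $d_1\ge d_2$, and then $\dot d_1\ge\frac12\Lambda d_1$.
\end{proof}

\begin{definition}
Let $\gamma$ be admissible, and let $L>0$ be finite and at most its length. For $|\alpha|\le\delta^{1/2}$, let $s_*$ be the first time in $[0,L]$ at which the shot meets the wall, with $s_*=L$ if there is none. The target map is
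\[
\mathcal T(\alpha)=\delta^{1/2}\,Z_2(s_*)/W(s_*).
\]
\end{definition}

\begin{lemma}\label{Ltarget}
The target map is continuous and has exactly one zero $\alpha(\gamma,L)$. For fixed $\gamma$ and $L$, this zero is a holomorphic function of $\omega$. If $\gamma$ is infinite, then $\alpha(\gamma,L)$ converges uniformly in $\omega$, as $L\to\infty$, to a value $\alpha(\gamma)$ whose shot never meets the wall.
\end{lemma}

\begin{proof}
By Lemma \ref{Lconf} the shot exists up to and slightly beyond $s_*$. On the wall,
\[
\frac{d}{ds}|Z_2|\ge\big(\tfrac34\Lambda-C\delta^{-1/2}\big)W>0\ge\dot W,
\]
with one-sided derivatives at corners. The crossing is therefore transversal, so $s_*$ and $\mathcal T$ are continuous. On the circle $|\alpha|=\delta^{1/2}$ we have $s_*=0$ and $\mathcal T(\alpha)=\alpha$. Hence $\mathcal T$ has Brouwer degree one at $0$, and it has a zero.

A zero is a shot which avoids the wall on $[0,L]$ and has $Z_2(L)=0$. By Lemma \ref{Lsep} it is unique, and $\partial_\alpha Z_2(L)\ne0$ there. The implicit function theorem gives holomorphic dependence on $\omega$. Lemma \ref{Lsep} also gives $|\alpha(\gamma,L)-\alpha(\gamma,L')|\le Ce^{-\Lambda L/2}$ for $L'>L$. If the limiting shot met the wall, then all nearby shots would meet it by a fixed time, which is false.
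\end{proof}

We now compare different paths. Let $\gamma,\tilde\gamma$ be admissible for the same $\omega$ and of the same type, with $|\gamma-\tilde\gamma|\le c\delta$ on $[0,L]$. If $\tilde X(s)\in\mathcal K$ is a shot along $\tilde\gamma$, then $\Phi^{\gamma(s)-\tilde\gamma(s)}(\tilde X(s))\in\mathcal K'$ is the shot along $\gamma$ with the same parameter. By Lemma \ref{Lsep},
\[
|\alpha(\gamma,L)-\alpha(\tilde\gamma,L)|\le Ce^{-\Lambda L/2}.
\]
Next let $\gamma^u$, $0\le u\le1$, be admissible paths of one type with $|\gamma^u(s)-\gamma^{u'}(s)|\le C(1+s)|u-u'|$. Subdividing $[0,1]$, we obtain
\begin{equation}\label{deform}
|\alpha(\gamma^0,L)-\alpha(\gamma^1,L)|\le C\delta^{-1}(1+L)e^{-\Lambda L/2}.
\end{equation}
For infinite paths this implies $\alpha(\gamma^0)=\alpha(\gamma^1)$. Moving $\omega_*$ along a segment, or $\theta$ along an interval, we see that $\alpha(\gamma)$ has a single value $\aI(\omega)$ on the admissible paths of type I, and a single value $\aII(\omega)$ on those of type II.

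\begin{lemma}\label{Lprop}
For large $\rho$, the functions $\aI$ and $\aII$ are holomorphic near $\mathcal Q_\rho=\mathcal Q\cap\{|\omega|\ge\rho\}$ and are bounded by $|\omega|^{-1/2}$. For $t\ge\rho$,
\[
\aII(t)\in\R,\qquad |\aI(it)-\aII(it)|\le e^{-ct}.
\]
\end{lemma}

\begin{proof}
For $\omega\in\mathcal Q_\rho$, the type I path with $\omega_*=\omega$ and the type II path with $\theta=\pi/2-\eta_2$ are admissible. The first statement thus follows from Lemma \ref{Ltarget}.

For $\omega=t$ we may use $\gamma(s)=is$. By (a) and (b), the map
\[
(\sigma,p,Z_0,Z_1,Z_2)\mapsto(1/\bar\sigma,-\bar p,\bar Z_0,\bar Z_1,\bar Z_2)
\]
takes the shot with parameter $\alpha$ along this ray to the shot with parameter $\bar\alpha$. Indeed, it sends $(M,p,Y,y,w)$ to $(-\bar M,-\bar p,\bar Y,\bar y,-\bar w)$, $K_j$ to $-\bar K_j$, and $v$ to $\bar v$. The unique zero of $\mathcal T$ is therefore real.

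For $\omega=it$, all segments with $0\le\theta\le\pi/2-\eta_2$ are admissible of type III. They include the initial pieces of the two paths named at the start of the proof. Apply Lemma \ref{Lsep} on these two segments, and \eqref{deform} between them, with $L=s_0$ and $\Lambda=\frac12t\sin\eta_2$. This gives the exponential bound.
\end{proof}

The second use of degree is the following variant of Carleman's formula. It rests on the fact that $\frac1{2\pi}\Delta\log|S|$ counts the zeros of a holomorphic map $S$ with their local degrees, all of which are positive.

\begin{lemma}\label{LCarl}
Let $S$ be holomorphic near $\mathcal Q_\rho$, with $|S|\le1$ on $\mathcal Q_\rho$ and $|S(it)|\le e^{-ct}$ for $t\ge\rho$. Then $S(t)$ is real for arbitrarily large real $t$.
\end{lemma}

\begin{proof}
Suppose not. Increasing $\rho$, we may assume that $\Im S\ne0$ on $[\rho,\infty)$ and that $S\ne0$ on the arc $\mathcal Q\cap\{|\omega|=\rho\}$. On $\Omega=\mathcal Q_\rho\cap\{|\omega|\le T\}$ consider the harmonic function
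\[
G=\big(|\omega|^{-2}-T^{-2}\big)\Re\omega\ge0.
\]
For $b>0$ the function $u=\frac12\log(|S|^2+b)$ is smooth and subharmonic. Green's formula gives
\[
0\le\int_{\partial\Omega}(G\,\partial_nu-u\,\partial_nG).
\]
Let $b\to0$ and examine the four sides. The inner arc contributes an amount bounded independently of $T$. On the outer arc $G=0$ and $\partial_nG\le0$, so its contribution is non-positive. On the real side $\partial_nG=0$, and the Cauchy--Riemann equations turn the contribution into $\int_\rho^TG\,d\arg S$. This is at most $2\pi/\rho$, because $|\arg S|<\pi$ and $G$ decreases to zero there. On the imaginary side $G=0$, and the contribution is
\[
\int_\rho^T(t^{-2}-T^{-2})\log|S(it)|\,dt\le-c\log(T/\rho)+c/2.
\]
For large $T$ the sum is negative, a contradiction.
\end{proof}

The last lemma brings us back to the real line. It is also proved in Section \ref{sec4}.

\begin{lemma}\label{Lreal}
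Let $\omega>0$ be large and suppose that $\alpha=\aI(\omega)$ is real. Then \eqref{sys}--\eqref{recover} define a positive, even, real-analytic solution $r$ of \eqref{ODE} on $\R$. It satisfies \eqref{asym} with a slope $c_*+o(1)$, and $r-r_0=o(1)$ in $C^2$ on each compact interval.
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
By Lemma \ref{Lprop}, the function $S=\aI-\aII$ satisfies the hypotheses of Lemma \ref{LCarl}, and $\Im S=\Im\aI$ on the real axis. Hence $\aI(\omega_n)$ is real along a sequence $\omega_n\uparrow\infty$. Apply Lemma \ref{Lreal} with $\ep_n=1/\omega_n$.
\end{proof}

\section{The Remaining Proofs}\label{sec4}
We first study the limit equation on the two axes and describe the roots $K_j$ by a conformal map. We then prove Lemmas \ref{Lconf} and \ref{Lreal} and the corollaries.

\subsection{The Limit Equation}

\begin{proof}[Proof of Lemma \ref{Llimit}]
The function $\ell=r_x/r$ satisfies $\ell_x=r^{N-2}(1-x\ell)$. It is positive for $x>0$ and decreases wherever $x\ell>1$. So $\ell$ is bounded, the solution is global, and $r\ge1$. The function $q=x\ell-1$ satisfies
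\[
q_x=x^{-1}-(xr^{N-2}-x^{-1})q.
\]
The coefficient in parentheses is at least $x/2$ for $x\ge2$, so $q=O(x^{-2})$. Since $(\log(r/x))_x=q/x$, we obtain $r/x\to c_*\in(0,\infty)$ and $p_0=(1+q)r/x\to c_*$. In particular $\zeta\to\infty$, and $D\log M_0=r/x+(N-1)p_0\to Nc_*$.

For $\ep=0$ we have $Y=y$, and the first line of \eqref{sys} reads
\begin{equation}\label{sys0}
\begin{gathered}
DM_0=Np_0M_0+y_0-p_0^2,\qquad Dp_0=y_0,\\
Dy_0=\big((N+1)p_0-M_0\big)y_0-(N-1)p_0^3.
\end{gathered}
\end{equation}
Hence $D(M_0y_0)=(-M_0+O(1))M_0y_0+O(M_0)$, and $M_0y_0$ is bounded. Integrating $Dp_0=y_0$ gives $p_0-c_*=O(1/M_0)$. Finally $D\log M_0-Nc_*=O(1/M_0)$ is integrable.
\end{proof}

We also need the limit on the imaginary axis $\zeta=is$. Put
\begin{equation}\label{abm}
a=-i(1+s)p,\qquad b=(1+s)^2P,\qquad m=-i(1+s)M,\qquad t=\log(1+s).
\end{equation}
For $\ep=0$ these variables satisfy
\begin{equation}\label{sink}
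\begin{gathered}
a_t=a+b-a^2,\qquad m_t=m+b-Nam,\\
b_t=2b-(N-1)ab+m(b-a^2),
\end{gathered}
\end{equation}
with $(a,b,m)=(0,1,0)$ at $t=0$. The equilibrium $(1,0,0)$ has eigenvalues $-1$, $2-N$, $2-N$, so it is a sink.

The solution converges to this sink. To see this, set $x=i\xi$ in \eqref{limit} and write $\ell=-r_\xi/r$. Then $\ell_\xi=r^{N-2}(1+\xi\ell)$. Thus $\ell$ is positive and increasing, the solution is global, and $r$ decays exponentially. Since $N>2$, the linear equation for $\ell$ has integrable coefficients, so $\ell$ has a finite positive limit. With $ds=d\xi/r$ we have $(1/r)_s=\ell$, whence $sr\ell\to1$. The formulas $p=i\ell r$, $P=r^N(1+\xi\ell)$ and $M=i\xi r^{N-1}$ now give $(a,b,m)\to(1,0,0)$.

Gronwall's inequality on a bounded interval, followed by a quadratic Lyapunov function at the sink, gives the following consequence.
\begin{itemize}
\item[($*$)] If a complex forcing term with sufficiently small supremum norm is added to \eqref{sink}, the solution starting at $(0,1,0)$ stays within distance $1/2$ of the unforced one.
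\end{itemize}

\subsection{A Conformal Map}
The relations between the roots give
\begin{equation}\label{rel}
i\mu=v(1-v^2),\qquad v^2(1+\nu+\nu^2)=1.
\end{equation}
The Joukowski map $\sigma\mapsto v$ takes the unit disc conformally onto the complement, in the Riemann sphere, of $J=[-2/\sqrt3,2/\sqrt3]$. By \eqref{rel}, $\nu$ is not real when $v\notin J$. For $0<\sigma<1$ we have
\begin{equation}\label{realroots}
\mu>0,\quad K_0<0,\quad K_2=\bar K_1,\quad v=\frac{\sigma^{-1}+\sigma}2-i\,\frac{\sigma^{-1}-\sigma}{2\sqrt3},
\end{equation}
so that $-\pi/6<\arg v<0$. In particular $\sigma=1$ corresponds to $v=1$ on the lower side of $J$.

On the quadrant $\Re v>0>\Im v$ define, with the principal logarithm,
\[
\chi=3v+\log\frac{1-v}{1+v}-a_*,\qquad a_*=\sqrt3-\log(2+\sqrt3)\in(0,1).
\]
Then
\begin{equation}\label{dchi}
d\chi=\frac{3v^2-1}{v^2-1}\,dv=v\,\frac{d\mu}\mu.
\end{equation}
As a function of $v^2$ this is a Schwarz--Christoffel map. As $v$ increases from $0$ to $1/\sqrt3$ and then to $1$, the point $\chi$ moves along the real axis from $-a_*$ to $0$ and back to $-\infty$. For $v>1$ it traverses the line $\Im\chi=\pi$ from left to right, passing $a_*+i\pi$ at $v=2/\sqrt3$. The negative imaginary $v$-axis goes to the vertical half-line below $-a_*$. The quadrant is therefore mapped conformally onto
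\[
\{\Im\chi<\pi\}\setminus\big((-\infty,0]\cup\{\Re\chi\le-a_*,\ \Im\chi\le0\}\big).
\]
After reflection in $\Im\chi=\pi$, the inverse $v(\chi)$ is holomorphic and omits $J$ on
\[
\Pi=\{0<\Im\chi<\pi\}\cup\{\Re\chi>0,\ \Im\chi<\pi\}\cup\{\Re\chi>a_*\}.
\]
This defines $\sigma(\chi)$ on $\Pi$, with $|\sigma|<1$. Near $\sigma=1$,
\begin{equation}\label{near}
e^\chi=\beta_0\,i\mu\,(1+O(\mu)),\qquad \nu=i\mu\,(1+O(\mu)),\qquad \beta_0=\tfrac14e^{3-a_*}.
\end{equation}
So $e^\chi$ is a local coordinate there, and $\sigma(\chi)$ extends to a half-plane $\Re\chi\le-A$, on which it is close to $1$. Since $\Pi$ is connected, \eqref{near} also shows that $0<\arg\nu<\pi$ on $\Pi$. We set $\beta=\log(\beta_0B)$.

Let $\mathcal C$ be the image of $0<\sigma<1$ in the $\chi$-plane, and put
\[
\Pi_1=\{\Re\chi\le2\eta,\ 0\le\Im\chi\le2\},\qquad \Pi_2=\{\Re\chi\ge\eta/2,\ \Im\chi\le2+\Re\chi\}.
\]
On the lower edge of $\Pi_1$ we take boundary values from above.

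\begin{lemma}\label{Lgeo}
There are $\eta\in(0,1/4)$ and $\eta_1\in(0,\pi/6)$ such that:
\begin{enumerate}[(i)]
\item $\arg\nu\le\pi/2+\Im\chi-3\eta$ on $\Pi_1$;
\item $\Im\chi\ge\eta$ on $\mathcal C\cap\{\Re\chi\le2\eta\}$;
\item $\arg\nu\le\pi-2\eta_1$ and $|\sigma|\le C/|\chi|$ on $\Pi_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\pi-\arg\nu$ as a positive harmonic function of $\xi=e^\chi$ in the upper half-plane. The interval $0<\xi\le1$ corresponds to $1/\sqrt3\le v<1$, where $0<\nu\le1$. So the boundary value there is $\pi$. By the maximum principle, $\pi-\arg\nu$ is at least the angle at $\xi$ of the triangle with vertices $0,1,\xi$. If $|\xi|\le1$, this angle is at least the angle at $1$, hence at least $(\pi-\arg\xi)/2$. Thus
\[
\arg\nu\le\tfrac12(\pi+\Im\chi)\qquad\text{for }\Re\chi\le0,\ 0<\Im\chi<\pi.
\]
The function $\pi/2+\Im\chi-\arg\nu$ is continuous on the strip $0\le\Im\chi\le2$. We have shown that it is positive where $\Re\chi\le0$, including the lower edge. By \eqref{near} it tends uniformly to $\pi/2$ as $\Re\chi\to-\infty$. Compactness gives (i) for all small $\eta$.

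By \eqref{realroots} and \eqref{dchi}, the curve $\mathcal C$ is the graph of a decreasing function. It starts from $-\infty+i\pi/2$ and does not meet $(-\infty,0]$. This gives (ii) for small $\eta$.

Finally, $\Pi_2$ is a closed subset of $\C$ contained in $\Pi$. As $\chi\to\infty$ in it, $v\sim\chi/3$ and $\nu\to e^{2\pi i/3}$. This gives (iii).
\end{proof}

We fix $\eta$ and $\eta_1$, and set
\[
\Pi_0=\{\Re\chi\le-A\}\cup\big(\Pi_1\cap\{\Im\chi\ge\eta/3\}\big)\cup\Pi_2.
\]
The closure of $\sigma(\Pi_0)$ is a compact subset of $\C\setminus\mathcal B$, and
\begin{equation}\label{lower}
|\mu|,\ |\nu|\ge c\min(1,e^{\Re\chi})\qquad\text{on }\Pi_0.
\end{equation}

\subsection{Confinement of the Shots}
For the proof of Lemma \ref{Lreal} we need one more family of paths. Suppose that $\omega>0$ and $\alpha$ are real, and let $0\le\tau\le\infty$. The path $\gamma_\tau$ follows the real solution of \eqref{sys} for $s\le\tau$, so that $d\zeta/ds=1/|v|$ and $\theta=\arg v$. For $s>\tau$ it follows the rule \eqref{rule} with $\omega_*=\omega$. We take $W$ and $\Lambda$ as for type I. On the real part of the path, $M=xr^{N-1}\ge0$, so \eqref{realroots} gives
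\begin{equation}\label{realpart}
-\pi/6<\theta\le0,\qquad Z_1=\bar Z_2,\qquad \lambda_0=-|\omega\nu|.
\end{equation}
We prove Lemma \ref{Lconf} for the paths $\gamma_\tau$ as well.

\begin{proof}[Proof of Lemma \ref{Lconf}]
Each case is a continuity argument: we assume some bounds on an initial interval and improve them there. The estimate for $Z_1$ is always the same. Wherever $|F_1|\le C\delta^{-1/2}W$ and $\lambda_1\le-\Lambda$, we have
\[
\frac{d}{ds}|Z_1|\le-\Lambda|Z_1|+C\delta^{-1/2}W,\qquad \dot W\ge-2W.
\]
So the initial inequality $|Z_1|\le W$ persists. On a real part it follows from \eqref{realpart}. We may therefore assume $|Z_1|\le2W$ below, provided that we check the bound on $F_1$.

\medskip
\noindent{\bf Case (1): type III.} Assume that $(M,p,Y)$ is within distance $1$ of its initial value. Then $\sigma=1+O(\delta)$. Solving the definitions of $Z_1,Z_2$ for $y,w$ gives
\begin{equation}\label{yw}
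|y-Y|+|w|\le C(W+\delta|Y|).
\end{equation}
So $X$ lies in a fixed compact set, the $F_j$ are bounded, and $\lambda_0=O(|M|)$. By \eqref{sys}, $(M,p,Y)$ has bounded derivative. The assumption is improved if $s_0$ is small.

\medskip
\noindent{\bf Case (2): type II.} Define $a,b,m$ by \eqref{abm}, and assume that they are within distance $1$ of the solution of \eqref{sink}. Then $p,M=O((1+s)^{-1})$ and $Y,P=O((1+s)^{-2})$. Again $\sigma=1+O(\delta)$, and \eqref{yw} gives $y=Y+O(W)$ and $w=O(W)$. By \eqref{Fj} and the bound on $E_0$, we have $F_j=O((1+s)^{-2})$. Thus \eqref{conf} holds. Since
\[
\frac d{ds}=\frac{\dot\gamma}{v}D=i\big(1+O(\eta_2+\delta)\big)D,
\]
the triple $(a,b,m)$ solves \eqref{sink} with a forcing term of size $O(\eta_2+\delta^{1/2})$. We fix $\eta_2<\pi/4$ so small that ($*$) improves the assumption.

\medskip
\noindent{\bf Case (3): type I and $\gamma_\tau$, up to $\Re\gamma=t_1$.} Let $s_k$ be the time at which $\Re\gamma=t_k$, for $k=1,2$. Evaluate $M_0,p_0,y_0$ at $\zeta=s$, and put
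\[
\mathcal E=\frac{|M-M_0|}{1+M_0}+|p-p_0|+|Z_0-y_0|.
\]
Take $\kappa\le1/8$ and assume that $\mathcal E\le1$. For $s\le\min(s_1,t_1+1)$ we then have $|M|\le C\delta^{-1/8}$, $\Re M\ge-1$ and $\sigma=1+O(\delta^{7/8})$. Hence $\dot\gamma$ and $\dot\gamma/v$ are both $1+O(\delta^{1/4})$, and in particular $s_1=t_1+o(1)$. Moreover,
\[
\omega K_0=-M(1+O(\mu^2)),\qquad |Y-Z_0|+|y-Z_0|+|w|\le C\delta^{1/2}.
\]
It follows that \eqref{conf} holds, with $\lambda_0\le2$. It also follows from \eqref{sys}, \eqref{NF} and \eqref{Fj} that $(M,p,Z_0)$, as a function of $s$, solves \eqref{sys0} up to errors $O(\delta^{1/8})$.

When subtracting \eqref{sys0}, write
\[
MZ_0-M_0y_0=M(Z_0-y_0)+y_0(M-M_0),
\]
and use $\Re M\ge-1$ and $|y_0|\le C/(1+M_0)$. This yields $\dot{\mathcal E}\le C_1\mathcal E+C\delta^{1/8}$, with $C_1$ independent of $\kappa$. Since $\mathcal E(0)=0$, we can fix $\kappa$ so small that $\mathcal E\le C\delta^\kappa$ on $[0,s_1]$. This improves the assumption. By Lemma \ref{Llimit}, at $s=s_1$,
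\begin{equation}\label{ats1}
|Z_0|+|p-c_*|\le C\delta^\kappa,\qquad M=Be^{Nc_*\gamma}(1+o(1))=B\delta^{-\kappa}(1+o(1)).
\end{equation}

\medskip
\noindent{\bf Case (4): type I and $\gamma_\tau$, for $s\ge s_1$.} Assume that $\sigma$ lies in a fixed compact neighbourhood of $\overline{\sigma(\Pi_0)}$ disjoint from $\mathcal B$, and that
\[
|Z_0|\le1,\qquad |p-c_*|\le\delta^{\kappa/2},\qquad |M|\ge\delta^{-\kappa/2}.
\]
Then $P$ and the $F_j$ are bounded. We follow $\chi$ along the shot. By \eqref{dchi},
\begin{equation}\label{chidot}
\dot\chi=\dot\gamma\,(Np+P/M)=Nc_*\dot\gamma\,\big(1+O(\delta^{\kappa/2})\big).
\end{equation}
We have $s_2=O(|\log\delta|)$. So \eqref{near} and \eqref{ats1} give, with the appropriate branch at $s_1$,
\begin{equation}\label{chi}
\chi=\beta-\log|\omega_*|+i(\pi/2-\varphi)+Nc_*\gamma+o(1)\qquad\text{on }[s_1,s_2].
\end{equation}

We claim that $\chi$ stays in $\Pi_0$. On $[s_1,s_2]$, formula \eqref{chi} shows that
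\begin{equation}\label{upper}
\Re\chi\le\eta+o(1),\qquad \Im\chi\le\pi/2-\varphi+\eta+o(1),
\end{equation}
and that $\Re\chi(s_2)=\eta+o(1)$. On a type I path, more precisely,
\[
\Im\chi=\frac\pi2-\varphi+\eta\,\frac{\Re\gamma-t_1}{t_2-t_1}+o(1).
\]
So either $\Im\chi\ge\eta/3$ or $\Re\chi\le-c|\log\delta|$. Also, $\Im\chi<0$ is possible only when $\Im\chi=o(1)$ and $\varphi=\pi/2-o(1)$. On $\gamma_\tau$ we have $\Im\chi\ge\eta-o(1)$ throughout $[s_1,s_2]$. Indeed, $\Im\chi(s_1)=\pi/2+o(1)$, Lemma \ref{Lgeo}(ii) applies on the real part, and $\Im\gamma$ increases after it. For $s\ge s_2$ the direction $\theta$ lies in $[\eta_1-\pi/2,\eta_1]$ in all cases. By \eqref{chidot}, $\chi$ then stays in $\Pi_2$, with $\Re\chi\ge\eta/2+c(s-s_2)$.

This proves the claim, and improves the assumption on $\sigma=\sigma(\chi)$. Since $\Re\chi$ increases, \eqref{lower} and \eqref{ats1} give
\[
|M|,\ |\omega\nu|\ge c\delta^{-\kappa}.
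\]

Next, $\lambda_0=-|\omega\nu|\sin\vartheta$, where $\vartheta=\arg\omega+\theta+\arg\nu$ and $\arg\omega=\varphi+O(\delta)$. There are four possibilities.
\begin{itemize}
\item On a real part, $\sin\vartheta=1$ by \eqref{realpart}.
\item On the second leg of \eqref{rule} with $\Im\chi\ge0$, we have $c/|\log\delta|\le\vartheta\le\pi-\eta$. The lower bound comes from $\theta$, and the upper bound from Lemma \ref{Lgeo}(i) and \eqref{upper}.
\item On the second leg with $\Im\chi<0$, we have $\vartheta=\pi/2+o(1)$ by \eqref{near}.
\item On the third leg, $\eta_1/2\le\vartheta\le\pi-\eta_1/2$ by Lemma \ref{Lgeo}(iii).
\end{itemize}
Therefore $\lambda_0\le-c\delta^{-\kappa}/|\log\delta|$. The equation for $Z_0$ and \eqref{ats1} now give $|Z_0|\le C\delta^\kappa|\log\delta|$. By \eqref{inverse} and Lemma \ref{Lgeo}(iii),
\begin{equation}\label{pdot}
|\dot p|=|y/v|\le C|\sigma|^3\max_j|Z_j|\le\frac{C\delta^\kappa|\log\delta|}{(1+(s-s_2)_+)^3}.
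\end{equation}
Hence $|p-c_*|\le C\delta^\kappa|\log\delta|^2$. All the assumptions are improved, and \eqref{conf} holds.
\end{proof}

\subsection{Return to the Real Line}

\begin{proof}[Proof of Lemma \ref{Lreal}]
Call $\tau<\infty$ \emph{good} if the shot along $\gamma_\tau$ exists and satisfies $|Z_2|\le\delta^{1/2}$ for all $s\ge0$. The value $0$ is good by the definition of $\aI(\omega)$.

Let $\tau$ be good. Then \eqref{conf} holds along $\gamma_\tau$, and for $s\ge\tau$,
\[
\frac d{ds}|Z_2|\ge\tfrac34\delta^{-2/3}|Z_2|-C.
\]
Since $Z_2$ is bounded, this forces $|Z_2|\le C\delta^{2/3}$ for $s\ge\tau$, with $C$ independent of $\tau$.

Now let $\tau\le\tau'\le\tau+c\delta$, with $c$ small. By \eqref{flow} the real solution continues up to $\tau'$. The paths $\gamma_\tau$ and $\gamma_{\tau'}$ are graphs over the real $\psi$-axis, with slopes at most $1$ in absolute value. Their slopes differ only over an interval of length at most $\tau'-\tau$, because \eqref{rule} depends only on $\Re\psi$. So, beyond time $\tau$, the new shot is obtained from the old one by applying $\Phi^u$ with $|u|\le2c\delta$. During this flow $|dZ_2/du|\le C\delta^{-1}|Z_2|+C$. Thus the new shot satisfies $|Z_2|\le C\delta^{2/3}<\delta^{1/2}$ for $s\ge\tau$, and $\tau'$ is good.

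By induction every $\tau$ is good. The real solution therefore exists for all $s\ge0$ and obeys the estimates of Cases (3) and (4). By \eqref{pdot}, $p$ has a limit $p_\infty=c_*+o(1)>0$. Moreover $P$ is bounded, $\sigma\to0$, $M\to\infty$ and $y=O(\sigma^2)\to0$. As $D\log M=Np+P/M$ is bounded for large $s$, we have $\zeta\to\infty$. Hence $x\to\infty$ by \eqref{recover}, and $r$ is a positive, even, real-analytic solution on $\R$ with $r_x\to p_\infty$. The identities
\[
(r/x)_x=-Px^{-2}r^{1-N},\qquad r_x=r/x-P/M,\qquad rr_{xx}=y
\]
give \eqref{asym}. Finally, Case (3) shows that $p-p_0$ and $y-y_0$ are $o(1)$ on bounded $\zeta$-intervals. With \eqref{recover}, this gives the convergence in $C^2$.
\end{proof}

\subsection{Proof of Corollaries \ref{C1} and \ref{C2}}
For \eqref{SD}, take $N=4$ and
\[
U(\xi)=\lambda\,r(\ep\xi/\lambda),\qquad \lambda^2=2\ep.
\]
Write $g=(1+\ep^2p^2)^{-1/2}$, so that $Dg=-\ep^2g^3py$. The surface with radius $U$ has mean curvature $(g-\ep^2g^3y)/(\lambda r)$. Since $rD(f/r)=(D-p)f$, the function $h$ in Corollary \ref{C1} solves \eqref{SD} exactly when
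\begin{align*}
P&=-(D-p)\big[g\,(D-p)(g-\ep^2g^3y)\big]\\
&=(D-p)\big[g^2p+\ep^2g^4Dy-3\ep^4g^6py^2\big].
\end{align*}
Expanding and dividing by $g^4$ gives \eqref{ODE} with
\begin{align*}
E_0&=p^2\big(y+p^2+(2+\ep^2p^2)P\big)+3\ep^2g^2y^2\big(y-p^2-6\ep^2g^2p^2y\big),\\
E_1&=p\,(1+10\ep^2g^2y).
\end{align*}
Conditions (a)--(c) hold. Theorem \ref{T1} gives profiles with $a_n=\ep_nc_n$ and $U_n(0)^2=2\ep_n$, so they are distinct. By \eqref{asym} the principal curvatures are bounded, and so is $U_n-a_n|\xi|$. Hence $|h(z,t)-a_n|z||\le C_n(-t)^{1/4}$.

For \eqref{TF}, the profile equation is $\frac15(V-2\xi V')=(V^3V'''+V'/V)'$. Take $N=5/2$ and
\[
V(\xi)=\lambda\,r(\ep\xi/\lambda^2)^{1/2},\qquad \lambda^5=\tfrac52\ep^2.
\]
The equation becomes
\[
P=(D-p)\big[p+\ep^2\big(Dy-\tfrac52py+\tfrac34p^3\big)\big].
\]
This is \eqref{ODE} with $E_0=\frac52y^2-\frac{19}4p^2y+\frac34p^4$ and $E_1=\frac72p$, and (a)--(c) hold again. Theorem \ref{T1} gives distinct profiles with $b_n=(\ep_nc_n)^{1/2}$. The expansion of $V_n$ follows from \eqref{asym}, and it implies $|h(z,t)-b_n|z|^{1/2}|\le C_n(-t)^{1/5}$. \qed

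\end{document}
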